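\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\eps}{\varepsilon}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\ee}{\mathrm e}
\newcommand{\cH}{\mathcal H}

\title{Embedding Large Graphs into a Random Graph in One Round}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ferber, Luh and Nguyen proved that, for $\Delta\ge 5$, any given graph with
$(1-\eps)n$ vertices and maximum degree $\Delta$ appears in $G_{n,p}$ with high
probability once $p\gg (n^{-1}\log^{1/\Delta}n)^{2/(\Delta+1)}$. We give a short,
self-contained proof, based on the Cauchy--Schwarz inequality and a linear
recurrence for Fourier coefficients. It works for every $\Delta$ and needs only
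$p\ge Cn^{-2/(\Delta+1)}$. As a by-product, we show that at this density
$G_{n,p}$ contains all such graphs simultaneously.
\end{abstract}

\section{Introduction}

The binomial random graph $G_{n,p}$ has vertex set $[n]=\{1,\dots,n\}$, and its
edges are present independently, each with probability $p$. An event holds
\emph{with high probability} (whp) if its probability tends to $1$ as
$n\to\infty$. A question going back to Erd\H{o}s and R\'enyi \cite{ER} is how
large $p$ must be for $G_{n,p}$ to contain a given graph $H$ whp. Here we are
interested in graphs $H$ of bounded degree whose order is linear in $n$.

Write $\cH(x,\Delta)$ for the family of graphs with at most $x$ vertices and
maximum degree at most $\Delta$. Alon and F\"uredi \cite{AF} embedded any given
$H\in\cH(n,\Delta)$ for $p\gg(\log n/n)^{1/\Delta}$, and Riordan \cite{Rio}
improved the exponent by a second moment argument. Johansson, Kahn and Vu
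\cite{JKV} showed that the threshold for a $K_{\Delta+1}$-factor is
\[
p_\Delta=\bigl(n^{-1}\log^{1/\Delta}n\bigr)^{2/(\Delta+1)}.
\]
This factor is expected to be the hardest member of the family, in the following
strong sense (see \cite{FLN}). A graph is \emph{universal} for a family if it
contains every member of it.

\begin{conjecture}\label{conj}
If $\Delta$ is fixed and $p=\omega(p_\Delta)$, then $G_{n,p}$ is whp
$\cH(n,\Delta)$-universal.
\end{conjecture}

Ferber, Luh and Nguyen reached this density for a single almost-spanning graph.

\begin{theorem}[\cite{FLN}]\label{thm:FLN}
Fix $\eps,\delta>0$ and an integer $\Delta\ge5$, and let $p=\omega(p_\Delta)$.
If $n$ is large enough, then each $H\in\cH((1-\eps)n,\Delta)$ is contained in
$G_{n,p}$ with probability at least $1-\delta$.
\end{theorem}

Their proof removes the small dense subgraphs of $H$ and embeds the rest by
Riordan's theorem. It then restores the dense subgraphs in batches, using
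Janson's inequality and the Aharoni--Haxell theorem \cite{AH}.

The simplest proof we know of in the literature comes from the work of Frankston,
Kahn, Narayanan and Park \cite{FKNP}, who also handled spanning $H$. It applies
their fractional version of the Kahn--Kalai conjecture to the components of $H$
other than $K_{\Delta+1}$. That theorem, which builds on \cite{ALWZ} and has
short proofs in \cite{MNSZ,PP}, is proved by exposing the random graph in many
rounds and shrinking a family of fragments of copies of $H$ in each round. It
loses a factor of $\log n$, which is too much for the $K_{\Delta+1}$ components.
These need a separate result, namely \cite{JKV} or, in the almost-spanning case,
\cite{Ruc}.

In this paper we give a direct proof. It has no rounds of exposure, no fragments
and no case distinction for cliques, and it quotes no theorem about random graphs.
Call a graph \emph{$m$-sparse} if each of its connected subgraphs $C$ satisfies
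$e(C)\le m(v(C)-1)$; equivalently, its maximum $1$-density is at most $m$. Every
graph of maximum degree at most $\Delta$ is $\frac{\Delta+1}{2}$-sparse, so the
following result contains Theorem \ref{thm:FLN} (see Section \ref{sec:main}).

\begin{theorem}\label{thm:main}
Let $n,\Delta\in\mathbb N$, $m\ge1$ and $0<\eps<1$, and put
$K=10^7\Delta^5\eps^{-2}$. If $H\in\cH((1-\eps)n,\Delta)$ is $m$-sparse and
$p\ge Kn^{-1/m}$, then
\[
\P[G_{n,p}\text{ contains no copy of }H]\le \ee^{-\eps n}.
\]
\end{theorem}

In particular, neither the condition $\Delta\ge5$ nor the logarithm is needed in
Theorem \ref{thm:FLN}. These two improvements can also be obtained from
\cite{FKNP} and \cite{Ruc}, so our main point is the proof.

The method does yield more. Conlon, Ferber, Nenadov and \v{S}kori\'c \cite{CFNS}
proved almost-spanning universality for $p\ge n^{-1/(\Delta-1)+o(1)}$ and
$\Delta\ge3$. Very recently, Campos, Morris, Morris and Riordan \cite{CMMR} proved
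spanning universality for $p\ge n^{-2/(\Delta+2)+o(1)}$, using a container theorem
of Campos and Cheng \cite{CC}. Replacing the second moment in our proof by a higher
one gives the almost-spanning version of Conjecture \ref{conj}, which to our
knowledge is new.

\begin{theorem}\label{thm:univ}
For all $\Delta\ge2$ and $0<\eps<1$ there is a constant $C$ such that $G_{n,p}$
is whp $\cH((1-\eps)n,\Delta)$-universal whenever $p\ge Cn^{-2/(\Delta+1)}$.
\end{theorem}

Only the constant can be improved, since for $p=o(n^{-2/(\Delta+1)})$ there are
whp just $o(n)$ copies of $K_{\Delta+1}$. This extension is confined to Section
\ref{sec:univ} and plays no part in the proof of Theorems \ref{thm:FLN} and
\ref{thm:main}. We do not treat spanning graphs.

\medskip
{\bf Outline of the proof.} Let $f$ be the indicator that $G_{n,p}$ contains no
copy of $H$. By symmetry, all copies of a graph $F$ have the same Fourier
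coefficient, which forces this coefficient to be exponentially small in $e(F)$
(Section \ref{sec:prob}). Now plant a copy of $H$ one vertex at a time (Section
\ref{sec:plant}). Each new vertex changes the expectation of $f$ by a sum of error
terms, indexed by connected subgraphs of $H$. Using symmetry again, we move such a
subgraph to the $\eps n$ spare vertices and resume planting. Whenever all of $H$
has been planted, the term vanishes. So $\E f$ is controlled by terms in which the
spare vertices have run out, and these involve only Fourier coefficients of large
graphs. A single extremal choice does all the bookkeeping.

Several ingredients are borrowed. Lemma \ref{lem:count} is the standard
``spread'' estimate, as in \cite{FKNP,KMP}. Bounding the Fourier coefficients of a
graph property by symmetry, as in Lemma \ref{lem:fourier}, goes back to Friedgut
\cite{Fri}, and Li \cite{Li} recently combined the Fourier basis with spread
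measures to solve a different problem. The recurrence \eqref{eq:rec} and its
analysis are modelled on the inductive arguments of Shearer and Dobrushin for the
local lemma and for polymer partition functions; see Scott and Sokal \cite{SS}. The
step we have not seen elsewhere is the use of spare vertices to run such a
recurrence on the Fourier coefficients of $f$, which do not factor over components.

\subsection{Notation}

The numbers of vertices and edges of a graph $F$ are $v(F)$ and $e(F)$. We write
$F[S]$ for the subgraph induced on $S$, and $F\sqcup F'$ for a vertex-disjoint
union. The complete graph on $[n]$ is $K_n$, and a set of its edges is regarded as
a graph without isolated vertices. Logarithms are to the base $\ee$.

\section{Auxiliary results}\label{sec:aux}

Throughout this section we work in the setting of Theorem \ref{thm:main}. Let
$G=G_{n,p}$, and let $f$ be the indicator that $G$ contains no copy of $H$. Call a
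graph \emph{admissible} if it is $m$-sparse and has maximum degree at most
$\Delta$. Subgraphs and disjoint unions of admissible graphs are admissible. Put
\[
\sigma=8\Delta n^{-1/m}\qquad\text{and}\qquad\theta=\frac{\eps}{1000\Delta^2},
\]
so that the assumption $p\ge Kn^{-1/m}$ gives $\sigma/p\le\theta^2$.

\subsection{Probability estimates}\label{sec:prob}

For an edge $a$ of $K_n$, let $X_a=p^{-1}\mathbf 1[a\in E(G)]$ and $Y_a=X_a-1$.
For $F\subseteq K_n$, let $X_F$ and $Y_F$ be the corresponding products over
$a\in E(F)$. Then
\begin{equation}\label{eq:expand}
X_F=\sum_{A\subseteq E(F)}Y_A .
\end{equation}
The $Y_a$ are independent, with $\E Y_a=0$ and $\E Y_a^2\le1/p$. Hence the products
$Y_A$ over distinct edge sets $A$ are orthogonal, and $\E Y_A^2\le p^{-|A|}$. Up to
normalization, the numbers $\E[fY_A]$ are the Fourier coefficients of $f$.

\begin{lemma}\label{lem:count}
Let $F\subseteq K_n$ be admissible, and let $F^*$ be its image under a uniformly
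random permutation of $[n]$. Then $\P[T\subseteq E(F^*)]\le\sigma^{|T|}$ for every
$T\subseteq E(K_n)$.
\end{lemma}

\begin{proof}
Let $T$ have $t$ edges, $v$ vertices and $c$ components, so that $v\le2t$ and
$v-c\le t$. We may assume that $T$ embeds in $F$, and then $t\le m(v-c)$. There are
at most $n^c\Delta^{v-c}$ such embeddings: choose the image of one vertex in each
component, and continue along a spanning forest. The inverse of the random
permutation restricts to a uniformly random injection $V(T)\to[n]$, and the number
of these is $n(n-1)\cdots(n-v+1)\ge(n!)^{v/n}\ge(n/\ee)^v$. Therefore
\[
\P[T\subseteq E(F^*)]\le \ee^{v}\Delta^{v-c}n^{-(v-c)}
\le\bigl(\ee^2\Delta n^{-1/m}\bigr)^t\le\sigma^t.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:fourier}
Every admissible $F\subseteq K_n$ satisfies $|\E[fY_F]|\le\theta^{e(F)}$.
\end{lemma}

\begin{proof}
Let $A_1,\dots,A_N$ be the distinct edge sets of the copies of $F$ in $K_n$, and
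let $W=\frac1N\sum_iY_{A_i}$. Lemma \ref{lem:count} with $T=E(F)$ gives
$1/N\le\sigma^{e(F)}$. Both $f$ and the law of $G$ are invariant under permutations
of $[n]$, so $\E[fY_F]=\E[fW]$. By Cauchy--Schwarz and orthogonality,
\[
\E[fW]^2\le\E W^2\le p^{-e(F)}/N\le(\sigma/p)^{e(F)}\le\theta^{2e(F)}.\qedhere
\]
\end{proof}

\subsection{Planting $H$}\label{sec:plant}

The next lemma turns a bound on the Fourier coefficients into a bound on $\E f$.
For Theorem \ref{thm:main} we need only the case $B=1$.

\begin{lemma}\label{lem:key}
Suppose that $|\E[fY_F]|\le B\theta^{e(F)}$ for every admissible
$F\subseteq K_n$. Then $\E f\le B\ee^{-\eps n}$.
\end{lemma}

\begin{proof}
We may assume that $\E f>0$. A \emph{state} is a pair $(S,R)$, where
$S\subseteq V(H)$, $R$ is a (possibly empty) admissible graph without isolated
vertices, and $|S|+v(R)\le n$. Given a state, place copies of $H[S]$ and $R$ on
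disjoint sets of vertices of $K_n$, and define
\[
u(S,R)=\E\bigl[f\,X_{H[S]}\,Y_R\bigr].
\]
Any two placements differ by a permutation of $[n]$, so $u(S,R)$ depends only on
$S$ and the isomorphism type of $R$. We have $u(\emptyset,\emptyset)=\E f$. We also
have $u(V(H),R)=0$, because $X_H$ vanishes unless $G$ contains the placed copy of
$H$, and in that case $f=0$.

Let $b=2\Delta^2/\eps$, and choose a state $(S,R)$ that maximizes
\[
(1+\eps)^{|S|+v(R)}\,b^{e(R)}\,|u(S,R)|.
\]
Call the maximum $M$. Then $M\ge\E f>0$, and hence $S\ne V(H)$.

We claim that $v(R)>\eps n$. Suppose not. Pick $x\in V(H)\setminus S$ and let
$S'=S\cup\{x\}$. Since $|S'|+v(R)\le v(H)+\eps n\le n$, the pair $(S',R)$ is a
state. Fix a placement of it, expand $X_{H[S']}$ by \eqref{eq:expand}, and group the
edge sets $A$ according to the component $C$ of $x$ in the graph $(S',A)$. Once $C$
is fixed, the rest of $A$ is an arbitrary set of edges of $H[S'\setminus V(C)]$, so
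the group sums to $Y_C\,X_{H[S'\setminus V(C)]}$. Multiplying by $fY_R$, taking
expectations, and separating the case $C=\{x\}$, we get
\begin{equation}\label{eq:rec}
u(S',R)=u(S,R)+\sum_C u\bigl(S'\setminus V(C),\,R\sqcup C\bigr),
\end{equation}
where $C$ runs over the connected subgraphs of $H[S']$ that contain $x$ and have at
least one edge. At most $\Delta^{2k}$ of them have $k$ edges, since each of these is
traced by a closed walk of length $2k$ from $x$.

Every state in \eqref{eq:rec} other than $(S,R)$ has exactly $|S|+v(R)+1$ vertices
in total. Solving for $u(S,R)$ and applying the maximality of $M$ to the other
terms, we obtain
\[
M\le\frac{M}{1+\eps}\Bigl(1+\sum_Cb^{-e(C)}\Bigr)
\le\frac{M}{1+\eps}\sum_{k\ge0}\Bigl(\frac{\Delta^2}{b}\Bigr)^k
=\frac{M}{(1+\eps)(1-\eps/2)}<M.
\]
This contradiction proves the claim. As $R$ has no isolated vertices, it follows
that $e(R)>\eps n/2$.

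Finally, \eqref{eq:expand} and the hypothesis of the lemma give
\[
|u(S,R)|\le\sum_{A\subseteq E(H[S])}\bigl|\E[fY_{A\sqcup R}]\bigr|
\le B(1+\theta)^{e(H)}\theta^{e(R)}\le B\ee^{\eps n}\theta^{e(R)},
\]
where we used $\theta e(H)\le\theta\Delta n\le\eps n$. Since
$b\theta=1/500<\ee^{-6}$, we conclude that
\[
\E f\le M\le(1+\eps)^n\,B\ee^{\eps n}(b\theta)^{e(R)}
\le B\ee^{2\eps n-3\eps n}=B\ee^{-\eps n}.\qedhere
\]
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:FLN}}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:fourier}, we may apply Lemma \ref{lem:key} with $B=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FLN}]
We may assume that $\eps<1$. A subgraph of $H$ with $v\ge1$ vertices has at most
\[
\min\Bigl\{\frac{v(v-1)}2,\frac{\Delta v}2\Bigr\}\le\frac{\Delta+1}{2}(v-1)
\]
edges: use the first term if $v\le\Delta+1$, and the second otherwise. So $H$ is
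$\frac{\Delta+1}2$-sparse. For all large $n$, independently of $H$, we have
$p\ge Kn^{-2/(\Delta+1)}$ and $\ee^{-\eps n}\le\delta$. Now apply Theorem
\ref{thm:main}.
\end{proof}

\section{Proof of Theorem \ref{thm:univ}}\label{sec:univ}

As in \cite{CMMR}, we make the failure probability small enough for a union bound
over $H$. To do so we replace Cauchy--Schwarz by H\"older's inequality and a moment
bound of hypercontractive type, following the usual proof of the level-$k$
inequalities \cite[Chapter 9]{OD}.

\begin{lemma}\label{lem:high}
In the setting of Theorem \ref{thm:main}, let $q\ge2$ be an even integer and
suppose that $p\ge8qKn^{-1/m}$. Then $G_{n,p}$ fails to contain $H$ with
probability at most $\ee^{-q\eps n}$.
\end{lemma}

\begin{proof}
We keep the notation of Section \ref{sec:aux}; now $8q\sigma/p\le\theta^2$. Let
$F\subseteq K_n$ be admissible with $k$ edges, and let $W$ be as in the proof of
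Lemma \ref{lem:fourier}. Let $E_1,\dots,E_q$ be the edge sets of independent
uniformly random copies of $F$, and let $t_a$ be the number of them that contain the
edge $a$. Then $\E W^q$ is the mean of $\prod_a\E[Y_a^{t_a}]$ over the choice of
$E_1,\dots,E_q$. Put
\[
Z=\sum_{a:\,t_a\ge1}(t_a-1)=\sum_{i=1}^q\bigl|E_i\cap(E_1\cup\dots\cup E_{i-1})\bigr|.
\]
The product vanishes if some $t_a$ equals $1$. Otherwise $Z\ge qk/2$, and the
product is at most $p^{-Z}$, because $|Y_a|\le1/p$ gives $\E|Y_a|^t\le p^{1-t}$ for
$t\ge2$. Hence, with $\lambda=p/(q\sigma)\ge1$,
\[
\E W^q\le\lambda^{-qk/2}\,\E\bigl[(\lambda/p)^Z\bigr].
\]
For any fixed set $U$ of at most $qk$ edges, Lemma \ref{lem:count} gives
\[
\E\bigl[(\lambda/p)^{|E_i\cap U|}\bigr]
\le\sum_{T\subseteq U}\P[T\subseteq E_i]\,(\lambda/p)^{|T|}
\le(1+1/q)^{qk}\le\ee^k.
\]
Revealing $E_1,\dots,E_q$ in turn, we get $\E[(\lambda/p)^Z]\le\ee^{qk}$, and so
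$\E W^q\le(\ee^2q\sigma/p)^{qk/2}\le\theta^{qk}$. By H\"older's inequality,
\[
|\E[fY_F]|=|\E[fW]|\le(\E f)^{1-1/q}\,\theta^k.
\]
Lemma \ref{lem:key} now yields $\E f\le(\E f)^{1-1/q}\ee^{-\eps n}$, that is,
$\E f\le\ee^{-q\eps n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
There are at most $n^{\Delta n}$ graphs of maximum degree at most $\Delta$ on
$\lfloor(1-\eps)n\rfloor$ labelled vertices, and smaller graphs can be padded with
isolated vertices. Apply Lemma \ref{lem:high} with the least even
$q\ge(\Delta\log n+1)/\eps$ and take a union bound. This shows, for some
$C'=C'(\Delta,\eps)$ and all $n\ge2$ and $m\ge1$:
\begin{quote}
$(*)$ If $p\ge C'n^{-1/m}\log n$, then with probability at least $1-\ee^{-n}$ the
graph $G_{n,p}$ contains every $m$-sparse member of $\cH((1-\eps)n,\Delta)$.
\end{quote}

To remove the logarithm we separate the cliques, as in \cite{FKNP}. Each
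$H\in\cH((1-\eps)n,\Delta)$ is the disjoint union of some number $j$ of copies of
$K_{\Delta+1}$ and a $K_{\Delta+1}$-free graph $H'$. For a subgraph of $H'$ with
$v\ge2$ vertices, the ratio of its number of edges to $v-1$ is at most $\Delta/2$ if
$v\le\Delta$, at most $\frac{\Delta+1}2-\frac1\Delta$ if $v=\Delta+1$, and at most
$\frac{\Delta(\Delta+2)}{2(\Delta+1)}$ if $v\ge\Delta+2$. The last bound is the
largest, so $H'$ is $m'$-sparse for
\[
m'=\frac{\Delta(\Delta+2)}{2(\Delta+1)}<\frac{\Delta+1}2 .
\]

Let $n$ be large. For each $j\ge0$ with $(\Delta+1)j\le(1-\eps)n$, fix a partition
$[n]=V_1\cup V_2$ with $|V_1|=(\Delta+1)j+\lceil\eps n/3\rceil$. Both parts have
size at least $\eps n/3$. For every $H$ with this value of $j$, the cliques have at
most $(1-\eps/3)|V_1|$ vertices in total, and $v(H')\le(1-\eps/3)|V_2|$. Apply
Theorem \ref{thm:main} on $V_1$ with $m=(\Delta+1)/2$, and $(*)$ on $V_2$ with
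$m=m'$, in both cases with $\eps/3$ in place of $\eps$. The first application is
valid if $C$ is large enough, and the second because
$n^{-1/m'}\log n=o(n^{-2/(\Delta+1)})$. With probability $1-\ee^{-\Omega(n)}$, the
$j$ cliques embed in $V_1$ and every possible $H'$ embeds in $V_2$. A union bound
over the at most $n$ values of $j$ finishes the proof.
\end{proof}

\end{document}
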